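\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}{Claim}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{question}{Open Problem}
\newcommand{\El}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\bH}{\mathbf H}
\newcommand{\bG}{\mathbf G}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Maximal von Neumann Subalgebras of Property (T) Factors\\ and of Free Group Factors}
\author{Claude}
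\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the von Neumann algebra of every countable icc group is a maximal von Neumann subalgebra of a II$_1$ factor with property (T). In particular this holds for the hyperfinite II$_1$ factor, which answers a question of Chifan, Das and Khan. Countably many prescribed group factors can be made maximal in a single property (T) factor. The proof imposes infinite families of small cancellation relations of a fixed length. These recover the group unitaries as weak limits of words in the subalgebra and an arbitrary operator outside it.

In the opposite direction, we use random matrices and mutual information to show that no amenable subalgebra of the free group factor $\El(\mathbb F_\infty)$ is maximal.
\end{abstract}

\section{Introduction}

The left regular representation of a countable group $G$ generates the \emph{group von Neumann algebra} $\El(G)$. It is a II$_1$ factor exactly when $G$ is infinite and its nontrivial conjugacy classes are infinite (icc). By Connes' theorem \cite{Co76}, amenable icc groups all give the hyperfinite factor $\R$. Property (T) groups give the rigid factors of Connes and Jones \cite{CJ85}. Some of these factors determine the underlying group \cite{CIOS23} and others do not \cite{OAI26a,Zh26}. Every separable II$_1$ factor embeds into a property (T) factor \cite{CDI23}. We ask how large such a subalgebra can be.

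A proper von Neumann subalgebra $\mathcal P\subset\M$ is \emph{maximal} if no von Neumann algebra lies strictly between $\mathcal P$ and $\M$. Equivalently, $\mathcal P$ together with any one operator outside it generates $\M$. Ge asked whether a non-hyperfinite II$_1$ factor can have a maximal subfactor which is hyperfinite \cite[Section 3, Question 2]{Ge03}. Jiang and Skalski found such factors \cite{JS19}, and Jiang gave further examples of maximal subalgebras coming from maximal subgroups \cite{Ji19}.

For property (T) factors, Chifan, Das and Khan \cite{CDK19}, and independently Jiang and Skalski \cite{JS19}, constructed maximal subalgebras without property (T). Both proofs rest on Galois correspondences in the style of Choda \cite{Ch78}. The maximal subalgebras of \cite{CDK19} still contain a property (T) subfactor, so they are far from amenable. It was asked in \cite[Section 4]{CDK19} whether a property (T) factor can have a hyperfinite maximal subfactor. Our main result shows that it can, and that every other group factor occurs as well.

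\begin{thma}
Let $\{H_i\}_{i\in I}$ be any countable family of countable icc groups. There is an icc property (T) group $G$ which contains each $H_i$ as a malnormal subgroup, such that $\El(H_i)$ is a maximal von Neumann subalgebra of $\El(G)$ for every $i\in I$.
\end{thma}

\begin{corb}
Let $\mathcal P$ be the hyperfinite II$_1$ factor, a free group factor, or any amplification of the factor of a countable icc group. Then $\mathcal P$ is a maximal von Neumann subalgebra of uncountably many property (T) II$_1$ factors, no two of which are stably isomorphic.
\end{corb}

Groups with prescribed maximal \emph{subgroups} go back to Ol'shanskii and Obraztsov; see \cite{Ol91}. The difficulty in Theorem A is that an intermediate algebra has no reason to come from a subgroup. Since $H=H_i$ is malnormal, the $\El(H)$-bimodule $\ell^2(G\setminus H)$ is a multiple of the coarse bimodule. It therefore has a great many sub-bimodules which contain no group element, and no Galois correspondence applies.

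We use the multiplication instead. For all $g,s\in G\setminus H$ our group satisfies infinitely many relations
\begin{equation}\label{rel}
s=h_{j,1}\,g\,h_{j,2}\,g\cdots g\,h_{j,m},\qquad j\in\mathbb N,
\end{equation}
where $h_{j,i}\in H$ and $m$ does not depend on $j$. Substitute for $g$ an arbitrary operator $y$ orthogonal to $\El(H)$, and let $j\to\infty$. Modulo $\El(H)$, the right side converges weakly to $\tau(yu_g^*)^{m-1}u_s$. Because $m$ is fixed, this works however slowly the Fourier coefficients of $y$ decay.

Such families of relations cannot be imposed within the class of groups that are hyperbolic relative to $H$. We use the small cancellation theory of Ol'shanskii \cite{Ol93} and Osin \cite{Os10} over arbitrary hyperbolic Cayley graphs. A Ramsey-theoretic choice of the letters $h_{j,i}$ takes the place of local finiteness.

Maximal amenable subalgebras of free group factors also have coarse orthogonal complement \cite{HJKE25}. Nevertheless, for these factors Ge's question has the opposite answer.

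\begin{thmc}
No amenable von Neumann subalgebra of $\El(\mathbb F_\infty)$ is maximal. More precisely, each one is contained in a proper non-amenable von Neumann subalgebra.
\end{thmc}

By the isomorphism of the free group factors obtained in the preprint \cite{OAI26b}, Theorem C also holds for $\El(\mathbb F_n)$ with $n\geq2$. Our proofs do not use that result. The proof of Theorem C starts from a covering estimate for the commutant of a large finite dimensional algebra, which is familiar from free entropy theory \cite{Vo96,Ju07,Ha18}. We combine it with Shannon's bounds for Gaussian channels and Gaussian sources.

\section{Preliminaries}

\subsection{Notations and Terminology}

Von Neumann subalgebras are unital. We write $(u_g)_{g\in G}$ for the canonical unitaries of $\El(G)$, $\tau$ for its trace, and $E_{\mathcal P}$ for the trace preserving conditional expectation onto a subalgebra $\mathcal P$. For $G$ icc, $\El(G)$ has property (T) if and only if $G$ does \cite{CJ85}.

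A subgroup $H\leqslant G$ is \emph{malnormal} if $H\cap gHg^{-1}=1$ for all $g\notin H$. In that case the map $H\times H\ni(a,b)\mapsto agb$ is injective for each $g\notin H$. A sequence in a group \emph{tends to infinity} if it takes each value only finitely often. Normal closures are denoted by $\ncl{\cdot}$.

\subsection{Relative Presentations}

Let $\{H_i\}$ be a family of groups and let $X$ be a finite set. Put
\[
\mathfrak F=F(X)*(*_iH_i),\qquad \mathsf A=X^{\pm1}\sqcup\bigsqcup_i(H_i\setminus\{1\}).
\]
For a set $\mathsf S$ of words in $\mathsf A$, let $G=\mathfrak F/\ncl{\mathsf S}$. We write $\|W\|$ for the length of a word $W$, and $|W|_G$ for the $\mathsf A$-length of the element of $G$ that it represents. We call the presentation \emph{tame} if
\begin{itemize}
\item each $H_i$ embeds into $G$;
\item the words in $\mathsf S$ have bounded length;
\item there is $C$ such that each word $W$ which is trivial in $G$ equals, in $\mathfrak F$, a product of at most $C\|W\|$ conjugates of elements of $\mathsf S^{\pm1}$.
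\end{itemize}
The set $\mathsf S$ may be infinite. When it is finite, this is relative hyperbolicity in the sense of \cite{Os06a}.

An \emph{$H_i$-edge} of the Cayley graph $\Gamma(G,\mathsf A)$ is an edge labelled by a letter from $H_i\setminus\{1\}$. It \emph{lies in} the left coset of $H_i$ which contains its endpoints.

\begin{lemma}\label{tame}
For a tame presentation the graph $\Gamma(G,\mathsf A)$ is hyperbolic. Moreover, for every $\ell$ there is $K$ such that the following hold.
\begin{enumerate}
\item Each word of length at most $\ell$ which is trivial in $G$ equals, in $\mathfrak F$, a product of at most $K$ conjugates of elements of $\mathsf S^{\pm1}$ by words of length at most $K$.
\item Suppose a path of length at most $\ell$ has both endpoints in one coset of $H_i$, and has no $H_i$-edge lying in that coset. Then its label represents a product of at most $K$ of the $H_i$-letters which occur in $\mathsf S^{\pm1}$.
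\end{enumerate}
\end{lemma}

Hyperbolicity is \cite[Lemma 4.9]{DGO17}. Part 2 is \cite[Lemma 4.11]{DGO17}, applied to the edge which closes the path. Part 1 is read off from a van Kampen diagram of minimal type. Each edge of such a diagram lies on its boundary or on an $\mathsf S$-cell, so the number of edges is bounded \cite[Section 2.2]{Os06a}.

\subsection{Small Cancellation Techniques}

We call a word \emph{quasi-geodesic} in $G$ if each of its subwords $W$ satisfies $|W|_G\geq\|W\|/4$. Let $\mathsf R$ be a set of words closed under inversion and cyclic shifts. We say that $\mathsf R$ satisfies $C(\varepsilon,\rho)$ if its members are quasi-geodesic words of length at least $\rho$ and the following holds. If $R\equiv UV$ and $R'\equiv U'V'$ belong to $\mathsf R$ and
\[
U'=_GYUZ,\qquad \|Y\|,\|Z\|\leq\varepsilon,\qquad \max\{\|U\|,\|U'\|\}\geq\|R\|/1000,
\]
then $YRY^{-1}=_GR'$. This is the condition $C(\varepsilon,\mu,\lambda,c,\rho)$ of \cite{Os10} with $\mu=10^{-3}$, $\lambda=1/4$ and $c=0$. In the next theorem both $\mathsf A$ and $\mathsf R$ may be infinite.

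\begin{theorem}[{\cite[Lemma 4.4]{Os10}}]\label{osin}
Assume that $\Gamma(G,\mathsf A)$ is hyperbolic. There are $\varepsilon$ and $\rho$ such that the following holds for every $\mathsf R$ satisfying $C(\varepsilon,\rho)$. If a quasi-geodesic word represents a nontrivial element of $\ncl{\mathsf R}\leqslant G$, then it has a subword $W'$ with $W'=_GYUZ$, where $\|Y\|,\|Z\|\leq\varepsilon$, $UV\in\mathsf R$ for some word $V$, and $\|U\|>0.98\|UV\|$.
\end{theorem}

We also need the classical statement for amalgamated free products.

\begin{theorem}[{\cite[Theorem V.11.2]{LS77}}]\label{ls}
Let $R\in A_1*_{A_0}A_2$ be cyclically reduced with $2m$ syllables, and assume that its symmetrized closure satisfies $C'(1/100)$. Then every normal form of a nontrivial element of $\ncl R$ contains $q>1.94m$ consecutive syllables
\[
a_0^{-1}z_1a_1,\quad a_1^{-1}z_2a_2,\quad\dots,\quad a_{q-1}^{-1}z_qa_q,
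\]
where $a_0,\dots,a_q\in A_0$ and $z_1,\dots,z_q$ are consecutive syllables of a cyclic shift of $R^{\pm1}$.
\end{theorem}

\section{Monster Groups with Infinite Families of Relations}

\subsection{Sparse Sequences}

\begin{definition}
A sequence $(h_k)$ of distinct elements of a countable group $H$ is \emph{sparse} if the following holds. Let $v\in H*\langle x\rangle$ satisfy $v(h_k)\to\infty$, let $F\subset H$ be finite, and let $K\in\mathbb N$. Then for all large $k$ the element $v(h_k)$ is not a product of at most $K$ elements of $F\cup\{h_l^{\pm1}:l\neq k\}$.
\end{definition}

\begin{lemma}\label{sparse}
Every sequence of distinct elements of a countable group $H$ has a sparse subsequence. If $H$ is icc, it has a sparse sequence such that
\begin{equation}\label{mix}
h_kdh_k^{-1}\to\infty\quad\text{for all }d\in H\setminus\{1\}.
\end{equation}
\end{lemma}

\begin{proof}
There are countably many pairs $(v,w)$ with $v\in H*\langle x\rangle$ and $w\in H*F(x_1,\dots,x_r)$ for some $r$. By Ramsey's theorem and a diagonal argument, we may pass to a subsequence with the following property. For each pair there is $N$ such that, for indices at least $N$, the truth of
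\begin{equation}\label{ramsey}
v(h_k)=w(h_{l_1},\dots,h_{l_r}),\qquad k\notin\{l_1,\dots,l_r\},
\end{equation}
depends only on the order pattern of $(k,l_1,\dots,l_r)$.

Assume $v(h_k)\to\infty$. Suppose that \eqref{ramsey} holds for some pattern, and let $N+r\leq k<k'$. We can choose $l_1,\dots,l_r\geq N$ which form this pattern with both $k$ and $k'$. Then $v(h_k)=v(h_{k'})$, so $v(h_k)$ is eventually constant, a contradiction. Hence every solution of \eqref{ramsey} has an index below $N$.

It follows by induction on $r$ that only finitely many $k$ occur in solutions of \eqref{ramsey}. Indeed, substituting $h_l$ with $l<N$ for one variable of $w$ gives finitely many words in fewer variables. Given $F$ and $K$, only finitely many words $w$ are relevant, so the sequence is sparse.

Now let $H$ be icc. For $d\neq1$ and $d'\in H$, the set $\{h:hdh^{-1}=d'\}$ is empty or a coset of a subgroup of infinite index. By B.~H.~Neumann's lemma, finitely many such cosets do not cover $H$. So there is a sequence satisfying \eqref{mix}. It tends to infinity, and we pass to a sparse subsequence.
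\end{proof}

\begin{notation}\label{setup}
Let $T$ be a non-elementary torsion free hyperbolic group with property (T), for instance a torsion free uniform lattice in $Sp(2,1)$. Let $X$ be a finite generating set of $T$ and let $H_0<T$ be a maximal cyclic subgroup. Let $\{H_i\}_{i\in I}$ be as in Theorem A, with $0\notin I$. In each $H_i$, $i\in I\cup\{0\}$, fix a sparse sequence $(h^{(i)}_k)_k$, which for $i\in I$ satisfies \eqref{mix}. Fix also a partition $\mathbb N=J_1\sqcup J_2\sqcup\cdots$ into infinite sets.

A group with a tame presentation over $X$ and $\{H_i\}_{i\in I\cup\{0\}}$ is \emph{$n$-admissible} if, for each $i$, the subgroup $H_i$ is malnormal and all but finitely many of the $H_i$-letters in the relators have the form $(h_k^{(i)})^{\pm1}$ with $k\in J_1\cup\dots\cup J_n$.
\end{notation}

The subgroup $H_0$ is malnormal in $T$, and $T$ is hyperbolic relative to $H_0$ \cite{Os06b}. Hence $G_0=T*(*_{i\in I}H_i)$ is $0$-admissible.

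\subsection{Adding One Family of Relations}

\begin{proposition}\label{step}
Let $G$ be $(n-1)$-admissible. Let $H$ be one of the groups $H_i$, $i\in I\cup\{0\}$, with its sparse sequence $(h_k)$, and let $g,s\in G\setminus H$. Then there are $m\geq1000$ and pairwise distinct elements
\[
h_{j,i}\in\{h_k:k\in J_n\},\qquad j\in\mathbb N,\quad 1\leq i\leq m,
\]
such that the group $\bar G$ obtained by adding the relations \eqref{rel} is $n$-admissible, and $G\to\bar G$ is injective on the ball of radius $n$ in $\Gamma(G,\mathsf A)$.
\end{proposition}

\begin{proof}
Choose geodesic words $w$ and $w_0$ for $g$ and $s^{-1}$. Put $L=1+\max\{\|w\|,\|w_0\|\}$, and let $F$ be the set of $H$-letters in $w^{\pm1}$ and $w_0^{\pm1}$. Take $\varepsilon$ and $\rho$ from Theorem \ref{osin}. In Claim \ref{c5} we specify an integer $D\geq\varepsilon$, which depends only on $\varepsilon$ and the hyperbolicity constant of $\Gamma(G,\mathsf A)$. We take $m$ large in terms of these constants, $L$ and $n$.

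Once $m$ is fixed, all large $k\in J_n$ have the following property.
\begin{enumerate}
\item[$(*)$] Suppose a closed path of length at most $10Lm$ has an edge labelled $h_k^{\pm1}$. Then, at another position, it has an $H$-edge which lies in the same coset and whose label is not in $F\cup\{h_l^{\pm1}:l\neq k\}$.
\end{enumerate}
To see this, cut the path along its $H$-edges in that coset. By Lemma \ref{tame}(2), each remaining segment represents a product of boundedly many $H$-letters from the relators of $G$. Apart from a finite set, those letters have the form $h_l^{\pm1}$ with $l\notin J_n$. So a failure of $(*)$ for infinitely many $k\in J_n$ would contradict sparseness.

Choose the $h_{j,i}$ among the elements $h_k\notin F$ with $k\in J_n$ which satisfy $(*)$. Put
\[
R_j\equiv w_0\,h_{j,1}\,w\,h_{j,2}\,w\cdots w\,h_{j,m},
\]
and let $\mathsf R$ be the set of cyclic shifts of the words $R_j^{\pm1}$. These words have a common length $\varrho$, and $m\leq\varrho\leq Lm$. The letters $h_{j,i}^{\pm1}$ in these words, and the edges carrying them, are called \emph{marked}. A \emph{line} is a bi-infinite path in $\Gamma(G,\mathsf A)$ labelled by repetitions of one word of $\mathsf R$. A subpath of length $\ell$ of a line has at least $\ell/L-1$ marked edges.

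\begin{claim}\label{c1}
Let $p$ be a subpath of a line, of length $\ell\leq2\varrho$ and with $r$ marked edges. The distance $d$ between its endpoints satisfies $d\geq r$ and $d\geq\ell/4$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c1}.} We first show that the marked edges $e_1,\dots,e_r$ of $p$ lie in distinct cosets. Otherwise choose $e_a$ and $e_b$ in the same coset with $b-a>0$ minimal. Since $g,s\notin H$, we have $b>a+1$. Close the part of $p$ strictly between $e_a$ and $e_b$ by at most one edge in that coset. By minimality, all other $H$-edges of this closed path in the coset of $e_{a+1}$ have labels in $F$. This contradicts $(*)$.

Let $q$ be a geodesic with the same endpoints as $p$. Applying $(*)$ to $pq^{-1}$, we find an $H$-edge of $q$ in the coset of each $e_a$. Thus $d\geq r$.

Next we show $d\geq\ell-3r$ by induction on $r$. If $r=0$, then $p$ is geodesic. Otherwise write $p=p_1e_1p_2$. A vertex of $q$ is within distance $1$ of both ends of $e_1$. The inductive hypothesis for $p_1$ and $p_2$ now gives $d\geq(\ell-1)-3(r-1)-2=\ell-3r$. Adding $3d\geq3r$ yields $4d\geq\ell$. $\hfill\blacksquare$

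\begin{claim}\label{c2}
Let $u,u'$ be paths labelled by subwords of words in $\mathsf R$. Assume that their initial vertices are at distance at most $D$, and so are their terminal vertices. Then each marked edge of $u$, other than the first $D+2$ and the last $D+2$, lies in the same coset as a marked edge of $u'$ carrying the same letter up to inversion.
\end{claim}

\noindent\emph{Proof of Claim \ref{c2}.} Join the corresponding endpoints by geodesics. By the inequality $d\geq r$ of Claim \ref{c1}, neither geodesic meets the coset of such a marked edge. Its letter occurs only once in $u$. So the edge provided by $(*)$ belongs to $u'$ and carries that letter or its inverse. $\hfill\blacksquare$

\begin{claim}\label{c3}
The set $\mathsf R$ satisfies $C(\varepsilon,\rho)$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c3}.} Its words are quasi-geodesic by Claim \ref{c1}, and $\varrho\geq m\geq\rho$. Let $R\equiv UV$, $R'\equiv U'V'$, $Y$ and $Z$ be as in the definition. By symmetry we may assume $\|U\|\geq\varrho/1000$. Let $u$ be the path starting at $Y$ with label $U$, and let $u'$ be the path starting at $1$ with label $U'$.

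As $m$ is large, Claim \ref{c2} applies to three consecutive marked edges of $u$. In particular, $R'$ is a cyclic shift of $R^{\pm1}$. A cyclic shift separates only one pair of consecutive marked letters. Hence $u$ has a subpath labelled $hw'h'$, with $h,h'$ marked and $w'\in\{w,w_0\}^{\pm1}$, and $u'$ or its inverse has a subpath with the same label, whose two marked edges lie in the same respective cosets.

Let $a,a'$ be the vertices at which the two copies of $w'$ start. Then $aH=a'H$ and $aw'H=a'w'H$. Since $H$ is malnormal, $a=a'$. So $u'$ runs along the line which extends $u$ and is labelled by repetitions of $R$, and it overlaps $u$ there.

Suppose $u$ and $u'$ run in opposite directions. Then $a$ lies on the line between their initial vertices, and also between their terminal vertices. Claim \ref{c1} gives $\|U\|\leq8\varepsilon$, which is false for large $m$. So they run in the same direction. Then $YRY^{-1}$ and $R'$ both represent the element that translates the line by one period. $\hfill\blacksquare$

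\medskip
Theorem \ref{osin} now applies. For large $m$, the subword $W'=_GYUZ$ that it provides satisfies
\begin{equation}\label{short}
|W'|_G\geq\frac{\|U\|}4-2\varepsilon\geq\frac{\varrho}{5},\qquad
|W'|_{\bar G}\leq\|YV^{-1}Z\|\leq\frac{\varrho}{40}.
\end{equation}

\begin{claim}\label{c4}
The map $G\to\bar G$ is injective on the ball of radius $n$, and the presentation of $\bar G$ is tame.
\end{claim}

\noindent\emph{Proof of Claim \ref{c4}.} By \eqref{short}, nontrivial elements of the kernel have length at least $\varrho/5>2n$. This gives the first assertion, and shows that each $H_i$ embeds into $\bar G$. The relators have bounded length.

For the isoperimetric inequality we argue as in \cite[Lemma 5.1]{Os10}. Let $W$ be a nonempty word which is trivial in $\bar G$. If $W$ has a subword $W''$ with $|W''|_G<\|W''\|/4$, replace it by a geodesic word of $G$. This uses at most $2C\|W''\|$ relators of $G$ and shortens $W$ by at least $\|W''\|/2$. Otherwise $W$ is quasi-geodesic, hence nontrivial in $G$, and we replace the subword $W'$ by $YV^{-1}Z$. This shortens $W$ by \eqref{short}. It uses boundedly many relators, because $\|W'\|\leq4(\varrho+2\varepsilon)$. Induction on $\|W\|$ gives a linear bound. $\hfill\blacksquare$

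\begin{claim}\label{c5}
Each $H_i$ is malnormal in $\bar G$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c5}.} Assume $\bar fa\bar f^{-1}=b$ with $\bar f\in\bar G$ and $a,b\in H_i\setminus\{1\}$. Let $W$ be a word for $\bar f$ which is geodesic in $\bar G$, and let $f\in G$ be the element it represents. It suffices to show that $z=faf^{-1}b^{-1}$ is trivial in $G$, since then $f\in H_i$.

Suppose $z\neq1$, and let $\gamma:[0,\ell]\to\Gamma(G,\mathsf A)$ be a geodesic from $1$ to $z$. Let $p_1$ be the path starting at $1$ with label $W$, and put $p_2=faf^{-1}p_1$. Both paths are geodesic in $G$ and in $\bar G$. Their terminal vertices are adjacent, and $p_2$ starts at a vertex adjacent to $z$. So $\gamma$ is, up to two edges, the base of an isosceles triangle. By hyperbolicity,
\begin{equation}\label{thin}
d(\gamma(t),p_1(t))\leq\delta_1,\qquad d(\gamma(\ell-t),p_2(t))\leq\delta_1\qquad(0\leq t\leq\ell/2),
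\end{equation}
where $\delta_1$ depends only on the hyperbolicity constant. Here $p_1$ and $p_2$ stay at their endpoints after time $\|W\|$.

Theorem \ref{osin} gives a segment $\gamma[\alpha,\beta]$ with label $W'$, and a path $u$ with label $U$ whose ends are $\varepsilon$-close to the ends of that segment. By stability of quasi-geodesics, each point of $\gamma[\alpha,\beta]$ is within $\delta_2$ of a vertex of $u$. The constant $\delta_2$ depends only on $\varepsilon$ and the hyperbolicity constant. We take $D\geq\max\{\varepsilon,2\delta_1+2\delta_2\}$.

By \eqref{short} we have $\beta-\alpha\geq\varrho/5$. If $\beta<\ell/2+\varrho/100$, apply \eqref{thin} at $\alpha$ and at $\beta-\varrho/100$. As $p_1$ is geodesic in $\bar G$, we get
\[
|W'|_{\bar G}\geq\varrho/5-\varrho/50-4\delta_1>\varrho/40,
\]
contrary to \eqref{short}. So $\beta\geq\ell/2+\varrho/100$. In the same way, $\alpha\leq\ell/2-\varrho/100$.

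Put $t_1=\ell/2-\varrho/100$ and $t_2=\ell/2-\varrho/200$. Choose a subpath $u_1$ of $u^{\pm1}$ with ends $\delta_2$-close to $\gamma(t_1)$ and $\gamma(t_2)$. Choose $u_2$ in the same way for $\gamma(\ell-t_1)$ and $\gamma(\ell-t_2)$. These two segments of $\gamma$ are $\varrho/100$ apart. By stability of quasi-geodesics, $u_1$ and $u_2$ are disjoint when $m$ is large, so they share no marked letter. On the other hand, by \eqref{thin} the ends of $faf^{-1}u_1$ are $D$-close to the ends of $u_2$. The path $u_1$ has length at least $\varrho/200-2\delta_2$, so it has more than $2D+4$ marked edges. This contradicts Claim \ref{c2}. $\hfill\blacksquare$

\medskip
Apart from the $h_{j,i}$, the new relators contain only finitely many different letters. Hence $\bar G$ is $n$-admissible.
\end{proof}

\subsection{The Limit Group}

We now iterate Proposition \ref{step}. The main point is that the relations \eqref{rel} determine $g$ and $s$, even after all later relations have been added.

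\begin{theorem}\label{monster}
There is a quotient $G$ of $T$ which contains each $H_i$, $i\in I$, as a proper malnormal subgroup and has the following property. Let $H=H_i$ with $i\in I$, and let $g,s\in G\setminus H$. Then there are $m\geq2$ and elements $h_{j,1},\dots,h_{j,m}\in H$, $j\in\mathbb N$, such that
\begin{enumerate}
\item the relation \eqref{rel} holds for every $j$;
\item if $t,k_1,\dots,k_{m-1}\in G\setminus H$ satisfy
\begin{equation}\label{eq}
t=h_{j,1}\,k_1\,h_{j,2}\,k_2\cdots k_{m-1}\,h_{j,m}
\end{equation}
for infinitely many $j$, then $t=s$ and $k_1=\dots=k_{m-1}=g$.
\end{enumerate}
\end{theorem}

\begin{proof}
Enumerate the triples $(i,g,s)\in(I\cup\{0\})\times G_0\times G_0$. Suppose $G_{n-1}$ has been constructed, and consider the $n$th triple. If the images of $g$ and $s$ in $G_{n-1}$ lie outside $H_i$, let $G_n$ be given by Proposition \ref{step}. Otherwise put $G_n=G_{n-1}$. Let $G$ be the direct limit. The map $G_n\to G$ is injective on the ball of radius $n+1$. Hence each $H_i$ embeds into $G$, and it is malnormal there because it is malnormal in every $G_n$.

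Pick $x\in X$ with $x\notin H_0$ in $T$. By injectivity on the ball of radius $1$, the element $x$ lies outside every $H_i$ in $G$. The relations added for the triples $(0,x,s)$ show that $G$ is generated by $x$ and $H_0$. So $G$ is a quotient of $T$.

Fix $H,g,s$ as in the statement. Take $m$, $h_{j,i}$ and the relators $R_j$ from a stage at which they were treated. Then part 1 holds. For part 2, lift $t,k_1,\dots,k_{m-1}$ to fixed words. The equations \eqref{eq} have bounded length, so those which hold in $G$ already hold in a single later group $G'=G_{n'}$. We work in $G'$, where $g,s,t,k_i$ all lie outside $H$. Let $\omega$ be a free ultrafilter which contains the set of $j$ satisfying \eqref{eq}.

\medskip
\noindent\emph{Step 1: Passing to an amalgam.} Let $\bH=H^\omega$ be the ultrapower and put $x_i=(h_{j,i})_j\in\bH$. Let $\bH_0\leqslant\bH$ be generated by $H$ and by all classes $(h_{l(j)})_j$ with $h_{l(j)}\notin\{h_{j,1},\dots,h_{j,m}\}$ for every $j$. Sparseness and \eqref{mix} give
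\begin{equation}\label{indep}
x_i,\ \ x_idx_i^{-1}\ \notin\ \langle\bH_0,\ x_{i'}\ (i'\neq i)\rangle\qquad\text{for all }i\text{ and all }d\in H\setminus\{1\}.
\end{equation}
Write $\mathfrak F=B*H$, where $B$ is the free product of the other factors. The elements of $\mathfrak F^\omega$ of bounded syllable length form the group $B^\omega*\bH$. Let $\bG_0$ be the image of $B^\omega*\bH_0$ in $(G')^\omega$. It contains $G'$ and $\bH_0$, and $G'\cap\bH_0=H$. Put
\[
\mathbf A=\bG_0*_{\bH_0}\bH,
\]
and consider the following elements of $\mathbf A$, both in normal form:
\[
R=s^{-1}x_1gx_2\cdots gx_m,\qquad W=t^{-1}x_1k_1x_2\cdots k_{m-1}x_m.
\]

We claim that $W\in\ncl R$. By Lemma \ref{tame}(1), the word $t^{-1}h_{j,1}k_1\cdots h_{j,m}$ equals, in $\mathfrak F$, a product of boundedly many conjugates of relators of $G'$ or their inverses, with conjugators of bounded length. Passing to the ultrapower gives such an identity in $B^\omega*\bH$. Each relator in it is the class of a sequence $(S_j)$ of relators of $G'$. If $S_j=R_j$ for $\omega$-almost all $j$, this class maps to $R$ in $\mathbf A$. Otherwise it lies in $B^\omega*\bH_0$, since outside a fixed finite set the $H$-letters of $S_j$ have the form $h_l^{\pm1}$ with $h_l\notin\{h_{j,1},\dots,h_{j,m}\}$. In that case its image in $\bG_0$, and hence in $\mathbf A$, is trivial. This proves the claim.

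\medskip
\noindent\emph{Step 2: Small cancellation in the amalgam.} Consider the axes of two conjugates $r,r'$ of $R^{\pm1}$ in the Bass--Serre tree of $\mathbf A$. At each vertex of type $\bH$ an axis turns through a double coset $\bH_0x_i^{\pm1}\bH_0$. By \eqref{indep}, this double coset determines $i$.

Suppose the two axes share an oriented segment with two consecutive vertices of type $\bH$ in its interior. The indices at these vertices determine the sign in $R^{\pm1}$ and the position along $R$. So some element conjugating $r$ to $r'$ fixes both vertices, and therefore the two edges between them. This element lies in a conjugate of $\bH_0\cap k\bH_0k^{-1}$ with $k\in\{g,s\}^{\pm1}$. That intersection is trivial, because $H^\omega$ is malnormal in $(G')^\omega$. Hence $r=r'$.

Thus the axes of distinct conjugates share at most four edges in the same direction, and pieces have at most ten syllables. As $m\geq1000$, condition $C'(1/100)$ holds and Theorem \ref{ls} applies.

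\medskip
\noindent\emph{Step 3: Most $k_i$ equal $g$.} Apply Theorem \ref{ls} to $W$. By \eqref{indep}, a syllable $x_i$ of $W$ can only correspond to $x_i^{\pm1}$. The indices increase along $W$, so the cyclic shift is one of $R$ and not of $R^{-1}$. We obtain indices $a<b$ with $b-a\geq0.95m$, and elements $\alpha_i,\beta_i\in\bH_0$, such that
\[
x_i=\alpha_i^{-1}x_i\beta_i\quad(a\leq i\leq b),\qquad k_i=\beta_i^{-1}g\,\alpha_{i+1}\quad(a\leq i<b).
\]
By malnormality, the fixed element $k_i$ has only one expression in $HgH$. So $\beta_i,\alpha_{i+1}\in H$ for $a\leq i<b$. For $a<i<b$ we then have $x_i\beta_ix_i^{-1}=\alpha_i\in H$, and \eqref{mix} forces $\alpha_i=\beta_i=1$. Hence $k_i=g$ for $a<i<b-1$.

\medskip
\noindent\emph{Step 4: The remaining syllables agree.} By Step 3, $W$ and $R$ have the common subword $x_{a+1}g\cdots gx_{b-1}$. Its cyclic complements in $W$ and in $R$ are equal modulo $\ncl R$. So
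\[
k'_0y_1k'_1\cdots y_rk'_r\equiv g'_0y_1g'_1\cdots y_rg'_r\pmod{\ncl R}.
\]
Here $y_1,\dots,y_r$ are the remaining $x_i$, and $r\leq m/10$. The pairs $(k'_l,g'_l)$ are $(t^{-1},s^{-1})$ and the remaining pairs $(k_i,g)$.

Suppose $k'_l\neq g'_l$ for some $l$. Take the largest such $l$ and put $d=k'_l(g'_l)^{-1}\in G'\setminus\{1\}$. Then $\ncl R$ contains
\[
k'_0y_1k_1'\cdots k'_{l-1}\,y_l\,d\,y_l^{-1}\,(g'_{l-1})^{-1}\cdots y_1^{-1}(g_0')^{-1},
\]
which is to be read as $d$ when $l=0$. If $d\notin H$, this is a normal form. If $d\in H$ and $l\geq1$, it is a normal form once $y_ldy_l^{-1}$ is treated as one syllable, by \eqref{indep}. In every case it is a nontrivial element of $\mathbf A$ involving at most $m/10$ of the $x_i$. By \eqref{indep}, none of its syllables lies in $\bH_0x_i^{\pm1}\bH_0$ for any other $i$. This contradicts Theorem \ref{ls}. Hence $t=s$ and $k_i=g$ for all $i$.
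\end{proof}

\section{Maximal von Neumann Subalgebras of Property (T) Factors}

We first turn Theorem \ref{monster} into an identity which holds for all operators.

\begin{proposition}\label{limit}
Let $G,H,g,s,m$ and $h_{j,i}$ be as in Theorem \ref{monster}. For $y\in\El(G)$ with $E_{\El(H)}(y)=0$, put
\[
\Phi_j(y)=u_{h_{j,1}}\,y\,u_{h_{j,2}}\,y\cdots y\,u_{h_{j,m}}.
\]
Then $\Phi_j(y)-E_{\El(H)}(\Phi_j(y))$ converges weakly to $\tau(yu_g^*)^{m-1}u_s$.
\end{proposition}

\begin{proof}
The sequence is bounded, so it suffices to show that
\begin{equation}\label{coef}
\lim_j\tau(\Phi_j(y)u_t^*)=\delta_{s,t}\,\tau(yu_g^*)^{m-1}\qquad\text{for all }t\in G\setminus H.
\end{equation}
Assume first that $y=\sum_ky(k)u_k$ is a finite sum over $k\in G\setminus H$. Then $\tau(\Phi_j(y)u_t^*)$ is the sum of $y(k_1)\cdots y(k_{m-1})$ over the solutions of \eqref{eq}. Only finitely many tuples can contribute, so \eqref{coef} follows from Theorem \ref{monster}.

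In general, approximate $y$ by Kaplansky's density theorem and subtract the expectation onto $\El(H)$. This gives finite sums $y'$ as above with $\|y'\|\leq2\|y\|$ and $\|y-y'\|_2$ arbitrarily small. We have
\[
\|\Phi_j(y)-\Phi_j(y')\|_2\leq(m-1)(2\|y\|)^{m-2}\|y-y'\|_2
\]
uniformly in $j$. So \eqref{coef} holds for $y$.
\end{proof}

\begin{proof}[\bf Proof of Theorem A]
We may assume that $I$ is nonempty. Let $G$ be as in Theorem \ref{monster} and let $H=H_i$ with $i\in I$. As a quotient of $T$, the group $G$ has property (T). Since $H$ is icc and malnormal, every nontrivial element of $G$ has infinitely many $H$-conjugates. So $G$ is icc. Also $\El(H)\neq\El(G)$.

Let $\El(H)\subsetneq\N\subseteq\El(G)$. Choose a nonzero $y\in\N$ with $E_{\El(H)}(y)=0$, and then $g\in G\setminus H$ with $\tau(yu_g^*)\neq0$. For any $s\in G\setminus H$, the operators in Proposition \ref{limit} belong to $\N$. They converge weakly to a nonzero multiple of $u_s$. Hence $\N$ contains every $u_s$, and $\N=\El(G)$.
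\end{proof}

\begin{proof}[\bf Proof of Corollary B]
Amplifying an inclusion of II$_1$ factors preserves property (T) and the lattice of intermediate algebras. Moreover, $\R=\El(H)$ for any amenable icc group $H$. So we may assume $\mathcal P=\El(H)$.

For each countable group $C$, apply Theorem A to the family $\{H,\,C*\mathbb F_2\}$. This gives a property (T) factor $\M_C$ in which $\mathcal P$ is maximal and whose unitary group contains $C$. Suppose every $\M_C$ were an amplification of one of countably many factors $\M_1,\M_2,\dots$. Then every $\M_C$ would embed into the separable II$_1$ factor $\R\,\bar\otimes\,\M_1\,\bar\otimes\,\M_2\,\bar\otimes\cdots$. This contradicts Ozawa's theorem that the unitary group of a separable II$_1$ factor cannot contain every countable group \cite{Oz04}.
\end{proof}

\section{Amenable Subalgebras of Free Group Factors}

In this section $\M=\El(\mathbb F_\infty)$ is generated by free standard semicircular elements $s_1,s_2,\dots$, and $\M_m=W^*(s_1,\dots,s_m)$. Theorem C follows from the next statement, since two free semicircular elements generate a non-amenable algebra.

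\begin{theorem}\label{free}
Let $\Q\subset\M$ be amenable. There are free semicircular elements $y,y'\in\M$ and a generator $z\in\{s_1,s_2,\dots\}$ such that $\|z-x\|_2\geq0.9$ for all $x\in W^*(\Q,y,y')$.
\end{theorem}

We use normalized GUE matrices $S$ of size $N$, with density proportional to $\exp(-N^2\tr(S^2)/2)$. For a random matrix $A$ we write $\|A\|_p^p=\mathbb E\tr|A|^p$. Then $\|S\|_2=1$ and $\|S\|_4^4\leq3$. H\"older's inequality gives, for arbitrary random unitaries $U$ and $V$,
\begin{equation}\label{holder}
\|U^*SU-V^*SV\|_2\leq2\|S\|_4\|U-V\|_4\leq4\|U-V\|_2^{1/2}.
\end{equation}
Let $I(\cdot\,;\cdot)$ denote mutual information, with natural logarithms. We use its chain rule and two standard Gaussian bounds \cite[Chapters 9 and 10]{CT06}.
\begin{enumerate}
\item[(a)] Let $\Xi$ be a pair of independent GUE matrices, independent of a pair $E=(E',E'')$ of random self-adjoint matrices. Then $I(E;E+\epsilon\Xi)\leq N^2\|E\|_2^2/(2\epsilon^2)$, where $\|E\|_2^2=\|E'\|_2^2+\|E''\|_2^2$.
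\item[(b)] If $Z$ is a GUE matrix and $A$ is a matrix valued function of a random variable $\mathsf D$, then $\|Z-A\|_2\geq\exp(-I(Z;\mathsf D)/N^2)$.
\end{enumerate}

\begin{proof}[\bf Proof of Theorem \ref{free}]
We divide the proof into four steps.

\medskip
\noindent\emph{Step 1: The choice of $y,y',z$.} After enlarging the atomic part of $\Q$, we may assume that $\Q$ is diffuse. By \cite{Co76}, it is generated by an increasing sequence $\Q_0\subset\Q_1\subset\cdots$ of finite dimensional subalgebras. Since $\Q$ is diffuse, the largest trace $t_k$ of a minimal projection of $\Q_k$ tends to $0$. Put $\eta_k=10^{-6}\cdot16^{-k}$, and pass to a subsequence such that
\begin{equation}\label{tk}
2t_k\log(3/\eta_k)\leq2^{-k}/100\qquad(k\geq0).
\end{equation}
The subfactors $\M_m$, $m\geq2$, increase to $\M$. By the usual perturbation of matrix units, there are integers $m_k$ with $m_{k+1}\geq m_k+2$, and unitaries $v_k\in\M$, such that
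\[
\|v_k-1\|_2\leq\eta_k,\qquad v_k\Q_kv_k^*\subset\M_{m_k}.
\]
Define
\[
z=s_{m_0+1},\qquad y=\sum_{k\geq1}2^{-k}s_{m_k+1},\qquad y'=\sum_{k\geq1}2^{-k}s_{m_k+2}.
\]
Then $y$ and $y'$ are free semicircular elements. Let $y_n,y_n'$ be the $n$th partial sums. We will prove that for every $n$,
\begin{equation}\label{goal}
\|z-x\|_2\geq0.9\quad\text{for all $x$ in the algebra generated by }v_n\Q_nv_n^*,\ y_n,\ y_n'.
\end{equation}
This suffices. Indeed, a polynomial in $y,y'$ with coefficients in some $\Q_l$ is a $\|\cdot\|_2$-limit of such elements as $n\to\infty$, and these polynomials are dense in $W^*(\Q,y,y')$.

\medskip
\noindent\emph{Step 2: Random unitaries.} Fix $n$. Let $N$ run through the multiples of a suitable integer, and choose unital embeddings $\pi=\pi_N:\Q_n\to M_N(\mathbb C)$ with $\tr\circ\pi_N\to\tau$. We suppress $N$ from the notation and take limits along a free ultrafilter.

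Let $S_1,S_2,\dots$ be independent GUE matrices, and let $\Sigma_k$ be the $\sigma$-algebra generated by $S_1,\dots,S_{m_k}$. By Voiculescu's theorem \cite{Vo91}, truncations of the $S_i$ define an embedding of $\M$ into the tracial ultraproduct of the algebras of bounded random matrices. The truncation errors tend to zero in every $\|\cdot\|_p$, $p<\infty$. If $(A_N)$ represents $x\in\M$, then $\tr(A_N)\to\tau(x)$ in probability.

For $0\leq k\leq n$, the algebra $v_k\Q_kv_k^*$ lies in the ultraproduct of the $\Sigma_k$-measurable matrices. Its minimal projections are equivalent there to the corresponding projections of $\pi(\Q_k)$, since the normalized ranks have the same limits. So there are $\Sigma_k$-measurable random unitaries $U_k$ such that, in the ultraproduct,
\[
U_k\pi(x)U_k^*=v_kxv_k^*\qquad(x\in\Q_k).
\]

Let $1\leq k\leq n$. The unitary $U_{k-1}^*v_{k-1}v_k^*U_k$ commutes with $\pi(\Q_{k-1})$, and it is within $2\eta_{k-1}$ of $U_{k-1}^*U_k$ in $\|\cdot\|_2$. It is represented by random unitaries in the commutant $\pi(\Q_{k-1})'\subset M_N(\mathbb C)$. This commutant has complex dimension $d_k\leq(t_{k-1}+o(1))N^2$. A volume estimate shows that its unitary group has an $\eta_{k-1}$-net, for the operator norm, with at most $(3/\eta_{k-1})^{2d_k}$ points.

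Let $W_k$ be a point of this net which is closest to $U_{k-1}^*U_k$ in the Hilbert--Schmidt norm. Then $W_k$ is $\Sigma_k$-measurable, and
\begin{equation}\label{net}
\lim_N\|U_k-U_{k-1}W_k\|_2\leq3\eta_{k-1}.
\end{equation}
By \eqref{tk}, the sum of the entropies of $W_1,\dots,W_n$ is at most $(0.02+o(1))N^2$.

\medskip
\noindent\emph{Step 3: The information bound.} Put
\[
Y_k=\sum_{l=1}^k2^{-l}(S_{m_l+1},S_{m_l+2}),\qquad \tilde Y_k=U_k^*Y_kU_k,\qquad Z_k=U_k^*S_{m_0+1}U_k,
\]
with $Y_0=0$. The matrix $Z_0$ is GUE, because $U_0$ is independent of $S_{m_0+1}$. For $1\leq k\leq n$ we have
\[
\tilde Y_k=W_k^*\tilde Y_{k-1}W_k+E_k+2^{-k}\Xi_k,
\]
where
\[
E_k=U_k^*Y_{k-1}U_k-(U_{k-1}W_k)^*Y_{k-1}(U_{k-1}W_k),\qquad \Xi_k=U_k^*(S_{m_k+1},S_{m_k+2})U_k.
\]
By unitary invariance, $\Xi_k$ is a pair of independent GUE matrices which is independent of $\Sigma_k$. The variables $Z_0$, $E_k$, $W_1,\dots,W_k$ and $\tilde Y_1,\dots,\tilde Y_{k-1}$ are $\Sigma_k$-measurable. Each entry of the pair $Y_{k-1}$ is a GUE matrix times a scalar of modulus at most $1$. So \eqref{holder} and \eqref{net} give $\lim_N\|E_k\|_2^2\leq96\eta_{k-1}$.

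Given $W_1,\tilde Y_1,\dots,\tilde Y_{k-1},W_k$, knowing $\tilde Y_k$ is the same as knowing $E_k+2^{-k}\Xi_k$. Therefore (a) yields
\[
I(Z_0;\tilde Y_k\mid W_1,\tilde Y_1,\dots,\tilde Y_{k-1},W_k)\leq I(E_k;E_k+2^{-k}\Xi_k)\leq(48\cdot4^k\eta_{k-1}+o(1))N^2.
\]
Let $\mathsf D=(W_1,\tilde Y_1,\dots,W_n,\tilde Y_n)$. By the chain rule,
\begin{equation}\label{info}
\lim_N\frac{I(Z_0;\mathsf D)}{N^2}\leq0.02+\sum_{k\geq1}48\cdot4^k\eta_{k-1}<0.03.
\end{equation}

\medskip
\noindent\emph{Step 4: Conclusion.} Put $W=W_1\cdots W_n$. By \eqref{holder} and \eqref{net},
\[
\lim_N\|Z_n-W^*Z_0W\|_2\leq\sum_{k\geq0}7\eta_k^{1/2}<0.01.
\]
Let $P$ be a noncommutative polynomial in two variables with coefficients in $\Q_n$. Write $P^\pi$ for the polynomial obtained by applying $\pi$ to its coefficients. The matrix $WP^\pi(\tilde Y_n)W^*$ is a function of $\mathsf D$. By (b) and \eqref{info},
\[
\lim_N\|Z_n-P^\pi(\tilde Y_n)\|_2\geq e^{-0.03}-0.01>0.9.
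\]
Conjugating by $U_n$ identifies the left side with $\|z-x\|_2$, where $x$ is the value of $P$ at $(y_n,y_n')$ with its coefficients conjugated by $v_n$. This proves \eqref{goal}.
\end{proof}

\noindent{\bf Final Remarks.} Theorem A and Corollary B cover group factors and their amplifications. The proof uses the group basis of $\El(H)$ in an essential way, and we have not been able to treat arbitrary II$_1$ factors. Theorem A also produces specially built property (T) groups, and Theorem C relies on a supply of exactly free generators. Neither argument decides Ge's question for a given property (T) group.

\begin{question}
Is every separable II$_1$ factor a maximal von Neumann subalgebra of a property (T) factor? Does $\El(G)$ have a hyperfinite maximal subfactor when $G$ is an icc hyperbolic group with property (T)?
\end{question}

\end{document}
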